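\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\title[]{Absolute Galois groups of surface germs and semi-global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fields $k((x,y))$ and $k((x))(y)$ have isomorphic absolute Galois groups for every field $k$ of characteristic zero. More generally, in residue characteristic zero, the absolute Galois group of the function field of a formal surface germ, or of a curve over a Laurent series field, depends only on the reduced closed fibre of a normal-crossing model. We also determine exactly what the group remembers. Over a sub-$p$-adic field it is the closed fibre up to blow-ups. Over an algebraically closed field it is the cardinality of the field and the dual graph with its genera, again up to blow-ups; the self-intersection numbers are lost.
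\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
By the theorem of Neukirch and Uchida (\cite{Uch}), a number field $K$ is determined by its absolute Galois group $G_K$. Grothendieck predicted a similar rigidity for function fields. For curves over number fields this was proved by Pop (\cite{Pop94}), and Mochizuki proved a relative form over every \emph{sub-$p$-adic} field, that is, every subfield of a finitely generated extension of $\mathbb{Q}_p$ (\cite{Moc}).

Over an algebraically closed field the answer depends on the dimension. The absolute Galois group of the function field of a complex curve is free (\cite{Dou}). From dimension $2$ on, Bogomolov conjectured that the group determines the field. This was established over $\overline{\mathbb{F}}_p$ by Bogomolov-Tschinkel and Pop (\cite{BT}, \cite{Pop12}), and the general case is the main theorem of the recent preprint \cite{OAI}.

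\subsection{}
This paper deals with the local counterpart of these questions in dimension $2$. We consider the fraction fields of complete local domains of dimension $2$, such as $k((x,y))=\operatorname{Frac}k[[x,y]]$, and the \emph{semi-global fields}, that is, the function fields of curves over $k((x))$. We call both \emph{surface fields}, and we assume that the residue field $k$ has characteristic $0$. Does $G_K$ determine a surface field $K$, and if not, what does it determine?

A good deal is known about these groups: split embedding problems over $k((x,y))$ are solved by Harbater-Stevenson (\cite{HS}), and quadratic forms and Brauer groups are studied in \cite{COP} and \cite{HHK}. As far as we know, the groups have not been classified.

\subsection{}
A surface field has a regular \emph{model} $X$ whose reduced closed fibre $X_0$ is a normal-crossing curve over $k$ (see~\ref{num:model}). For $k=\mathbb{C}$, the group $G_K$ is a limit of profinite completions of fundamental groups of plumbed $3$-manifolds (\cite{Mum}). These groups depend on the self-intersection numbers of the components of $X_0$. Indeed, by Neumann's work (\cite{Neu}), the fundamental group of the link of a surface singularity determines its minimal weighted graph in all but a few classes of cases. Our first result is that this information disappears in the limit.

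\begin{theorem}[\textrm{see Theorem~\ref{th:iso}}]
\label{th:A}
Let $K$ and $K'$ be surface fields with the same residue field $k$. If they have models whose reduced closed fibres are isomorphic over $k$, then $G_K$ and $G_{K'}$ are isomorphic over $G_k$. In particular,
\begin{align}
\label{eq:main}
G_{k((x,y))}\simeq G_{k((x))(y)}.
\end{align}
\end{theorem}

The two fields in~\eqref{eq:main} are not isomorphic, so the birational anabelian principle fails for surface fields, even for $k=\mathbb{Q}$. It also follows that their Witt rings are isomorphic (Corollary~\ref{cor:witt}). The equality of their Pythagoras numbers and of their $u$-invariants is due to Hu (\cite{Hu}).

\subsection{}
Over arithmetic residue fields nothing else is lost:

\begin{theorem}[\textrm{see Theorem~\ref{th:arith}}]
\label{th:B}
Let $K$ and $K'$ be surface fields with the same sub-$p$-adic residue field $k$. Then $G_K\simeq G_{K'}$ over $G_k$ if and only if $K$ and $K'$ have models with $k$-isomorphic reduced closed fibres.
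\end{theorem}

Over algebraically closed residue fields the classification is combinatorial:

\begin{theorem}[\textrm{see Theorem~\ref{th:geom}}]
\label{th:C}
Let $K$ and $K'$ be surface fields with algebraically closed residue fields $k$ and $k'$. Then $G_K\simeq G_{K'}$ if and only if $k$ and $k'$ have the same cardinality, and $K$ and $K'$ have models whose dual graphs are isomorphic by a map preserving the genera of the components.
\end{theorem}

For example, all rational surface singularities over $\mathbb{C}$ give the same group as a smooth point, and all cusp singularities give the same group as a Tate curve over $\mathbb{C}((x))$.

\subsection{}
When the self-intersection numbers agree, the isomorphism in Theorem~\ref{th:C} follows from Mumford's presentation and the compactness argument of Douady (\cite{Dou}). The new point is how to change these numbers. In the plumbing calculus, the weight of a vertex carrying a boundary component plays no role (\cite{Neu}), so a discrepancy can be absorbed by removing one horizontal divisor. It comes back, however, as soon as one blows up along that divisor. We replace it by infinitely many discrepancies which tend to $0$ in $\widehat{\mathbb{Z}}$, and treat each of them in the same way. A given finite quotient of $G_K$ then sees only finitely many discrepancies.

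The resulting isomorphism need not preserve the inertia groups of horizontal divisors. In this respect it resembles the wild Hilbert-symbol equivalences of global fields in \cite{PSCL}. For the converse statements we use the detection of valuations by Engler-Koenigsmann (\cite{EK}), and read off the dual graph from the supports of Brauer classes. Our method uses tameness throughout, and the case of positive residue characteristic is left open.

\section{Galois groups and closed fibres}

\subsection{}
Throughout the paper, $R$ is a complete noetherian normal local domain whose residue field $k$ has characteristic $0$. A \textbf{surface field} over $R$ is a field $K$ of one of the following kinds:
\begin{enumerate}
\item $\dim R=2$ and $K=\operatorname{Frac}R$;
\item $\dim R=1$ and $K$ is the function field of a smooth geometrically connected curve over $\operatorname{Frac}R$.
\end{enumerate}
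Objects attached to a second surface field $K'$ carry a prime.

\subsection{}
\label{num:model}
A \textbf{model} of $K$ is a regular integral scheme $X$, projective over $R$ and with function field $K$, whose reduced closed fibre $X_0$ is a simple normal-crossing divisor. We freely use resolution of singularities in dimension $2$ (\cite{Lip}): models exist, any two are dominated by a third which is obtained from each by blowing up closed points, and any divisor acquires simple normal crossings after such blow-ups. The curve $X_0$ is geometrically connected over $k$, and the map $G_K\to\pi_1(\operatorname{Spec}R)=G_k$ is surjective.

A closed point of $X_0$ is a \textbf{node} if it lies on two components, and is \textbf{free} otherwise. The \textbf{dual graph} $\Gamma(X)$ has the components as vertices and the nodes as edges. For a component $E$ we put $N_E=\mathcal{O}_X(E)_{|E}$. At a node $P\in E\cap F$, the fibre of $N_E$ is the tangent line $T_PF$.

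\subsection{}
A \textbf{vertical divisor} of $K$ is the valuation defined by a component of the closed fibre of some model. The other prime divisors of a model are called \textbf{branches}; they do not depend on the model. A branch is finite over $R$, so it is a local scheme and meets $X_0$ in a single point. Through every free point there is a branch $C$ which is \textbf{transversal}, meaning that $X_0+C$ has simple normal crossings.

A branch through $P_0\in X_0$ determines a sequence $P_0,P_1,\dots$ of infinitely near points, where $P_{n+1}$ is a closed point of the exceptional curve of the blow-up of $P_n$.

\begin{lemma}
\label{lm:branch}
The branches through $P_0$ correspond bijectively to the sequences $(P_n)$ such that, for all large $n$, the point $P_n$ is free and $k(P_{n+1})=k(P_n)$.
\end{lemma}
\proof
After finitely many blow-ups a branch becomes transversal, and two distinct branches become disjoint. It remains to realize a sequence, and we may assume that the conditions hold for all $n\geqslant0$. Let $u$ be an equation of $X_0$ at $P_0$. By induction we find $v_n\in\mathcal{O}_{X,P_0}$ with $v_{n+1}\equiv v_n\bmod u^{n+1}$, such that $(u,v_n/u^n)$ is a regular system of parameters at $P_n$. Let $v\in\widehat{\mathcal{O}}_{X,P_0}$ be the limit. Then $\widehat{\mathcal{O}}_{X,P_0}/(v)$ is a discrete valuation ring with uniformizer $u$, and it is finite over $R$ since $R$ is complete. The image of its spectrum in $X$ is the required branch.
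\endproof

\begin{definition}
Let $S$ be a non-empty finite set of branches and let $m\geqslant1$. We denote by $Q(S,m)$ the largest quotient of $G_K$ in which the inertia groups of the branches outside $S$ are trivial, and the inertia groups of all branches and all vertical divisors are killed by $m$.
\end{definition}

Every finite quotient of $G_K$ is a quotient of some $Q(S,m)$, so that
\begin{align}
\label{eq:lim}
G_K=\operatorname{lim}_{S,m}Q(S,m).
\end{align}

\subsection{}
\label{num:root}
Let $X$ be a model on which $Z=X_0\cup\bigcup_{C\in S}C$ has simple normal crossings. Let $\mathcal{X}\to X$ be the fibre product of the stacks of $m$-th roots of the components of $Z$ (\cite{Cad}). It is a regular Deligne-Mumford stack, proper over $R$. Its geometric stabilizer at a singular point of $Z$ is $\mu_m\times\mu_m$, with one factor for each of the two components.

Let $Y\subset X_0$ be a connected union of components. The points where $Y$ meets the other components of $Z$ are its \textbf{marked points}. We denote by $\mathcal{Y}$ the reduced inverse image of $Y$ in $\mathcal{X}$, and by $\mathcal{X}_0$ that of $X_0$. Each singular point $P$ of $Z$ lying on $Y$ gives a homomorphism, defined up to conjugation,
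\begin{align}
\label{eq:stab}
\rho_P:\mu_m\times\mu_m\to\pi_1(\mathcal{Y}).
\end{align}
The next two propositions are forms of the results of Grothendieck-Murre (\cite{GM}) and Mumford (\cite{Mum}).

\begin{proposition}
\label{prop:stack}
We have $Q(S,m)=\pi_1(\mathcal{X})\simeq\pi_1(\mathcal{X}_0)$. The inertia groups of a component $F$ of $Z$ are the conjugates of the image of the corresponding factor under $\rho_P$, for any singular point $P$ of $Z$ on $F$.
\end{proposition}
\proof
Consider a finite Galois extension of $K$ which is unramified at the branches outside $S$ and whose ramification indices along $Z$ divide $m$. The normalization of $\mathcal{X}$ in this extension is \'etale in codimension $1$ by Abhyankar's lemma, hence \'etale by purity. Conversely, in an \'etale cover of $\mathcal{X}$, the inertia group of any branch or vertical divisor comes from the stabilizer at its centre, and is therefore killed by $m$. This gives the first equality and the description of the inertia groups. The isomorphism follows from the existence theorem for proper stacks (\cite[Appendix A]{AV}) and the invariance of \'etale covers under nilpotent thickenings.
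\endproof

In particular, for $S_1\subset S$ and $m_1\mid m$, the kernel of $Q(S,m)\to Q(S_1,m_1)$ is the closed normal subgroup generated by the inertia groups of the branches in $S-S_1$ and the $m_1$-th powers of the inertia groups of the components of $Z$.

\begin{proposition}
\label{prop:pres}
Assume that $k$ is algebraically closed, and fix a generator $\zeta$ of $\mu_m$. Choose an orientation and a spanning tree of the dual graph of $Y$, and order the singular points of $Z$ on each component $E\subset Y$. Then $\pi_1(\mathcal{Y})$ has the following profinite presentation.
\begin{enumerate}
\item
Each $E\subset Y$ of genus $g$ contributes generators $h_E,\alpha_{E,1},\beta_{E,1},\dots,\alpha_{E,g},\beta_{E,g}$, and a generator $c_{E,P}$ for each singular point $P$ of $Z$ on $E$. The element $h_E$ commutes with all of these, and
\begin{align}
\label{eq:rel}
h_E^m=c_{E,P}^m=1,\qquad \prod_i[\alpha_{E,i},\beta_{E,i}]\cdot\prod_Pc_{E,P}\cdot h_E^{\deg N_E}=1.
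\end{align}
\item
Each node $P$ of $Y$, oriented from $E$ to $F$, contributes a generator $t_P$ with $t_Ph_Ft_P^{-1}=c_{E,P}$ and $t_Pc_{F,P}t_P^{-1}=h_E$. Moreover $t_P=1$ if $P$ belongs to the spanning tree.
\end{enumerate}
The map $\rho_P$ sends $(\zeta,1)$ to $h_E$ and $(1,\zeta)$ to $c_{E,P}$.
\end{proposition}
\proof
An \'etale cover of $\mathcal{Y}$ amounts to covers of its components together with isomorphisms over the nodes. So $\pi_1(\mathcal{Y})$ is the fundamental group of a graph of groups, and it suffices to treat the case $Y=E$.

Then $\mathcal{Y}$ is the gerbe of $m$-th roots of $N_E$ over the curve $E$, made an orbifold of order $m$ at its marked points. Let $P_1$ be one of them and let $e=\deg N_E$. As $\operatorname{Pic}^0(E)$ is divisible, we may replace $N_E$ by $\mathcal{O}(eP_1)$. This trivializes the gerbe over the complement $E^\circ$ of the marked points. Take the usual presentation of $\pi_1(E^\circ)$, with inertia generators $\gamma_P$ corresponding to $\zeta$. Then $\pi_1(\mathcal{Y})$ is the quotient of $\pi_1(E^\circ)\times\mu_m$ by the relations $\gamma_P^m=1$, and we let $h_E$ be the generator $\zeta$ of the second factor. The trivialization extends across $P\neq P_1$ and has order $e$ at $P_1$. Hence $c_{E,P}=\gamma_P$ for $P\neq P_1$ and $c_{E,P_1}=\gamma_{P_1}h_E^{-e}$, which gives~\eqref{eq:rel}.
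\endproof

\subsection{}
Let $k$ be arbitrary again. A \textbf{tail} is a sequence of distinct components $F_0,F_1,\dots,F_r,F_{r+1}=C$ of $Z$, with $C$ a branch, such that for $1\leqslant i\leqslant r$ the curve $F_i$ is a projective line over a fixed finite extension $\kappa$ of $k$, and meets the rest of $Z$ in exactly two $\kappa$-points, one on $F_{i-1}$ and one on $F_{i+1}$. Degrees on $F_i$ are taken over $\kappa$. Define integers $x_i$ by
\begin{align}
x_{r+1}=0,\qquad x_r=1,\qquad x_{i-1}+x_{i+1}=-\deg N_{F_i}\cdot x_i.
\end{align}

\begin{lemma}
\label{lm:tail}
If $Y$ contains $F_0,\dots,F_r$, then removing $F_1,\dots,F_r$ from $Y$ does not change $\pi_1(\mathcal{Y})$. If $P=F_0\cap F_1$, an inertia group of $C$ is
\begin{align}
\label{eq:tail}
\{\rho_P(\zeta^{-x_1},\zeta^{x_0}):\zeta\in\mu_m\}.
\end{align}
\end{lemma}
\proof
By~\eqref{eq:rel}, the geometric fundamental group of the stack above $F_i$ is $\mu_m\times\mu_m$, and the stabilizer at either of its two special points maps isomorphically onto it. So the residual gerbe at either point has the same fundamental group as this stack, and the first claim follows by gluing. Let $h_i$ be the element given by $\zeta$ in the factor of $F_i$. These elements commute, and $h_{i-1}h_{i+1}=h_i^{-\deg N_{F_i}}$. It follows that $h_i^{-x_{i+1}}h_{i+1}^{x_i}$ does not depend on $i$. For $i=r$ it equals $h_{r+1}$, whence~\eqref{eq:tail}.
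\endproof

\section{Matchings of closed fibres}

\subsection{}
Let $X$ and $X'$ be models of $K$ and $K'$, and let $Y\subset X_0$ and $Y'\subset X'_0$ be connected unions of components. The points where $Y$ meets the other components of $X_0$ are its \textbf{ends}. We compare $Y$ and $Y'$ in two ways, which correspond to Theorems~\ref{th:A} and~\ref{th:C}. The image of a point $P$ or a component $E$ is written $P'$ or $E'$.

\begin{definition}
\label{def:match}
\begin{enumerate}
\item
Assume that $k=k'$. An \textbf{algebraic matching} is a $k$-isomorphism $\iota:Y\to Y'$, together with a non-zero rational map of line bundles $\tau_E:N_E\dashrightarrow\iota^*N_{E'}$ for each $E\subset Y$. At each node $P\in E\cap F$ of $Y$, we require $\tau_E$ to be regular and equal to $d\iota:T_PF\to T_{P'}F'$. The \textbf{defect} is the divisor $\sum_E\operatorname{div}(\tau_E)$.
\item
Assume that $k$ and $k'$ are algebraically closed. A \textbf{numerical matching} is a Zariski homeomorphism $\iota:Y\to Y'$ preserving the genera of the components, together with a divisor on the regular locus of $Y$, the \textbf{defect}, whose degree on each $E$ is $\deg N_{E'}-\deg N_E$.
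\end{enumerate}
In both cases we require that $\iota$ maps the ends onto the ends and that the defect avoids them. A \textbf{matching} is a matching of either kind.
\end{definition}

\subsection{}
\label{num:exist}
By weak approximation on each component, every $k$-isomorphism $X_0\simeq X'_0$ underlies an algebraic matching. If $k$ and $k'$ are algebraically closed of the same cardinality, every isomorphism $\Gamma(X)\simeq\Gamma(X')$ preserving the genera comes from a numerical matching, since any bijection between the free points of $E$ and $E'$ will do.

\begin{lemma}
\label{lm:blow}
Let $P\in Y$ be a closed point which is neither an end nor in the support of the defect. Then the matching extends, with the same defect, to the inverse images of $Y$ and $Y'$ in the blow-ups of $P$ and $P'$.
\end{lemma}
\proof
The numerical case is clear. In the algebraic case, choose a linear isomorphism $T_PX\simeq T_{P'}X'$ which induces $d\iota$ on $T_PE$ and $\tau_E$ on $N_{E|P}$ for each component $E$ through $P$. At a node this is possible by Definition~\ref{def:match}. We obtain an isomorphism between the exceptional curves and between their normal bundles $\mathcal{O}(-1)$. On $E$ the new normal bundle is $N_E(-P)$, and we keep $\tau_E$. At the point where the exceptional curve meets $E$, its normal line is $T_PE$ and its tangent line is $\operatorname{Hom}(T_PE,N_{E|P})=N_E(-P)_{|P}$. So the conditions at the new nodes hold.
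\endproof

\begin{lemma}
\label{lm:extend}
Let $P\in E\cap F$ be an end of $Y$, with $E\subset Y$, and put $\kappa=k(P)$. Assume that $F$ is a projective line over $\kappa$ which contains exactly one other node of $X_0$, and that this node is $\kappa$-rational and not on $Y$. Assume the same for the component $F'\not\subset Y'$ through $P'$. Then the matching extends to $Y\cup F$ and $Y'\cup F'$, and the defect on $F$ can be taken to be $\deg N_{F'}-\deg N_F$ times a free $\kappa$-point.
\end{lemma}
\proof
Again the numerical case is clear. In the algebraic case, there is a unique isomorphism $F\simeq F'$ which matches the nodes and has differential $\tau_E(P)$ at $P$. There is a rational map $\tau_F$ with the prescribed divisor, and we rescale it so that $\tau_F(P)$ is the differential of $\iota_{|E}$.
\endproof

\subsection{}
\label{num:delta}
Suppose given an algebraic matching, and fix a component $E_0\subset Y$. Choose uniformizers of $E_0$ and $E'_0$ which correspond under $\tau_{E_0}$, compatible systems of roots of them, and extensions of the two valuations to $\overline{K}$ and $\overline{K'}$. Identify the residue fields of these extensions by an isomorphism extending $\iota$. Both decomposition groups are then identified with $\widehat{\mathbb{Z}}(1)\rtimes G_{k(E_0)}$, and we obtain an isomorphism over $G_k$
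\begin{align}
\label{eq:delta}
\delta:D\xrightarrow{\sim}D',\qquad D\subset G_K,\quad D'\subset G_{K'}.
\end{align}
These choices also give base points of $\mathcal{Y}$ and $\mathcal{Y}'$ above the generic points of $E_0$ and $E'_0$. They are not affected by blow-ups. For a numerical matching we let $D$ and $D'$ be trivial.

In both cases $Q(S,m)$ is topologically generated by the image of $D$ and finitely many other elements. Indeed, the kernel of $Q(S,m)\to G_k$ is finitely generated by Proposition~\ref{prop:pres}, and the image of $D$ in $G_k$ is open.

\begin{proposition}
\label{prop:level}
In the setting of~\ref{num:root} for both $K$ and $K'$, suppose given a matching of $Y$ and $Y'$ which maps the marked points onto the marked points and whose defect is divisible by $m$. Then there is an isomorphism
\begin{align}
\phi:\pi_1(\mathcal{Y})\xrightarrow{\sim}\pi_1(\mathcal{Y}')
\end{align}
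such that $\phi\circ\rho_P$ is conjugate to $\rho_{P'}$ for all $P$. In the algebraic case, $\phi$ is an isomorphism over $G_k$ and is compatible with $\delta$.
\end{proposition}
\proof
In the numerical case we identify the groups $\mu_m$ of $k$ and $k'$ by choosing generators. Since $\deg N_E\equiv\deg N_{E'}\bmod m$, the two presentations in Proposition~\ref{prop:pres} define the same group.

Consider the algebraic case. For $E\subset Y$, let $(L_E,s_E)$ be the restriction to $Y$ of $\mathcal{O}_X(E)$ with its canonical section. The stack $\mathcal{Y}$ is the reduction of the stack of $m$-th roots of these pairs and of the marked points. The bundle $L_E$ is glued from $N_E$ and the bundles $\mathcal{O}_F(E\cap F)$ for $F\neq E$, along the identifications $N_{E|P}=T_PF$. Write $\operatorname{div}(\tau_E)=m\Delta_E$. By the condition at the nodes, $\tau_E$ defines an isomorphism
\begin{align}
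L_E(m\Delta_E)\simeq\iota^*L_{E'}
\end{align}
which sends $s_E$ to $s_{E'}$. Let $(M_E,t_E)$ be the tautological root of $(L_E,s_E)$ on $\mathcal{Y}$. As $\mathcal{Y}$ is reduced, $t_E$ vanishes identically near the support of $\Delta_E$, so it is also a section of $M_E(\Delta_E)$. The pairs $(M_E(\Delta_E),t_E)$ define a morphism $\mathcal{Y}\to\mathcal{Y}'$ over $\iota$, and the inverse matching gives its inverse. This $k$-isomorphism is the identity on the stabilizers, and above the generic point of $E_0$ it is given by $\tau_{E_0}$. The result follows.
\endproof

\section{Construction of the isomorphism}

\subsection{}
A \textbf{chain} is a sequence $x=(x_i)_{i\geqslant0}$ of positive integers such that $x_0=1$, infinitely many terms are equal to $1$, and the numbers
\begin{align}
\label{eq:rec}
b_i=(x_{i-1}+x_{i+1})/x_i\qquad(i\geqslant1)
\end{align}
are integers. The construction rests on the following elementary lemma.

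\begin{lemma}
\label{lm:chain}
Let $a\in\mathbb{Z}$ and $N\geqslant1$. There are two chains $x$ and $x'$ such that
\begin{enumerate}
\item $x'_1-x_1=a$;
\item $N$ divides all the numbers $b_i-b'_i$, and each $m\geqslant1$ divides all but finitely many of them;
\item if $b_i\neq b'_i$, then $x_i\geqslant2$ and $x'_i\geqslant2$.
\end{enumerate}
\end{lemma}
\proof
Choose $x_1,x'_1\geqslant2$ with difference $a$. We proceed in rounds $n=1,2,\dots$. At the start of each round both sequences are defined up to some index $j$, with $x_j>x_{j-1}$ and $x'_j>x'_{j-1}$. Note that consecutive terms are coprime by~\eqref{eq:rec}.

Let $n$ be odd. Starting from $i=j$, and as long as $x_i>1$, let $x_{i+1}$ be the least positive residue of $-x_{i-1}$ modulo $x_i$. The terms decrease until we reach $x_r=1$, and we put $x_{r+1}=2$. For $j\leqslant i\leqslant r$ define
\begin{align}
b'_i=
\begin{cases}
b_i & \textrm{if } b_i\geqslant2\\
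1+n!N & \textrm{if } b_i=1
\end{cases}
\qquad\textrm{and}\qquad x'_{i+1}=b'_ix'_i-x'_{i-1}.
\end{align}
Since $b'_i\geqslant2$, the sequence $x'$ keeps increasing, so its terms in this range are at least $2$. If $b_i=1$, then $x_i=x_{i-1}+x_{i+1}\geqslant2$. Both sequences end with an increase, as required. For even $n$ we exchange the roles of $x$ and $x'$. Each sequence takes the value $1$ in every second round, and the three conditions hold.
\endproof

\subsection{}
\label{num:toric}
Chains describe blow-ups along a branch. Let $P$ be a free point on a component $E$, let $C$ be a transversal branch through $P$, and let $x$ be a chain. Define $y_i$ by $y_0=0$, $y_1=1$ and $y_{i+1}=b_iy_i-y_{i-1}$. The vectors $u_i=(x_i,y_i)$ satisfy $\det(u_i,u_{i+1})=1$, so their slopes increase. If $x_r=1$ with $r\geqslant1$, then $u_0,\dots,u_r,(0,1)$ is a regular subdivision of the first quadrant. Such a subdivision is obtained by repeatedly inserting the sum of two neighbours (\cite[\S2.5]{Ful}). The corresponding blow-ups of singular points of the total transform of $E+C$ above $P$ produce a tail
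\begin{align}
E=F_0,\ F_1,\ \dots,\ F_r,\ C
\end{align}
over $\kappa=k(P)$, with the following properties.
\begin{enumerate}
\item We have $\deg N_{F_i}=-b_i$ for $0<i<r$ and $\deg N_{F_r}=-x_{r-1}$. The bundle $N_E$ is replaced by $N_E(-x_1P)$.
\item The curve $F_i$ has multiplicity $x_i$ in the pull-back of $E$, and $y_i$ in the pull-back of $C$.
\item Passing to a larger $r$ only requires blow-ups above $F_r\cap C$.
\end{enumerate}
Since $y_r$ tends to infinity, a branch other than $C$ avoids the point $F_r\cap C$ for large $r$.

\subsection{}
\label{num:legs}
For the rest of this section we fix a matching of two entire closed fibres $X_0$ and $X'_0$. Let $P$ be a point of the defect, of multiplicity $a\neq0$, and assign to it the depth $d=0$. We attach to $P$ a \textbf{leg} of \textbf{weight} $a$ and depth $d$, as follows.

Choose transversal branches $C$ and $C'$ through $P$ and $P'$. Take chains $x$ and $x'$ as in Lemma~\ref{lm:chain} with
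\begin{align}
\label{eq:N}
N=(d+1)!\,|a|,
\end{align}
and blow up along $C$ and $C'$ as in~\ref{num:toric}. As $x'_1-x_1=a$, the defect at $P$ disappears, and $P$ becomes an end. By Lemma~\ref{lm:extend} the matching extends successively to $F_1,F_2,\dots$, where $F_i$ is matched with $F'_i$. The defect on $F_i$ is a single free point with multiplicity $b_i-b'_i$.

Whenever $b_i\neq b'_i$, we assign to this point the depth $d+1$ and attach a leg to it in the same way. The new leg is a \textbf{child} of the old one. We continue recursively and fix all choices once and for all. The blow-ups of a child take place above a free point of $F_i$, so they do not affect the matching along the rest of the parent.

By~\eqref{eq:N} and the recurrence~\eqref{eq:rec}, a leg of weight $a$ satisfies
\begin{align}
\label{eq:cong}
x_i\equiv x'_i\bmod a\qquad\textrm{for all }i.
\end{align}

\subsection{}
\label{num:stage}
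A \textbf{stage} consists of a finite set $\Lambda$ of legs, which contains the parents of its members, and an integer $s\geqslant1$, such that every member of $\Lambda$ of positive depth is attached to one of the curves $F_1,\dots,F_s$ of its parent. For each leg in $\Lambda$, perform the blow-ups up to indices $r,r'>s$ with $x_r=x'_{r'}=1$. We obtain two models.

Let $Y$ be the union of the original components and of the curves $F_1,\dots,F_s$ of the legs in $\Lambda$, and define $Y'$ likewise. Then $Y$ and $Y'$ are matched. The defect is supported at the points of $Y$ where a leg outside $\Lambda$ is attached, and its multiplicities are the weights of these legs. The rest of the closed fibre belongs to the tails $F_s,\dots,F_r,C$.

A closed point of $Y$ is \textbf{ordinary} if it is neither an end nor in the support of the defect. Such a point is not blown up in any larger stage, and the matching gives a bijection between the ordinary points on the two sides.

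\begin{lemma}
\label{lm:finite}
\begin{enumerate}
\item For each $m\geqslant1$, all but finitely many legs have weight divisible by $m$.
\item Every branch of $K$ which is not the branch $C$ of a leg passes through an ordinary point of some stage. The same holds for $K'$.
\end{enumerate}
\end{lemma}
\proof
The weight of a leg of depth $d$ is divisible by $d!$ and by the weight of its parent. So the legs whose weight is not divisible by $m$ form a set which is stable under taking parents, and they have depth less than $m$. There are finitely many legs of depth $0$, and each leg has finitely many children in this set by Lemma~\ref{lm:chain}(2). This proves (1).

Let $B$ be a branch as in (2). Suppose that it passes through the point where some leg is attached. By~\ref{num:toric} it eventually separates from the branch of this leg, so it passes either through an ordinary point or through the point where a child is attached. We must show that the second case cannot occur indefinitely.

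By Lemma~\ref{lm:chain}(3) and~\ref{num:toric}(2), a leg of depth $d$ is attached to a component of multiplicity at least $2^d$ in the pull-back of the original divisor $X_0$. If $B$ meets this component, then a local equation of $X_0$ has order at least $2^d$ on the normalization of $B$. This order is finite and does not change under blow-ups, which bounds $d$. The same argument applies to $K'$.
\endproof

\subsection{}
For each ordinary point $P$, apply Lemma~\ref{lm:blow} recursively to $P$ and to all its infinitely near points, and fix the choices. This identifies the points infinitely near to $P$ with those infinitely near to $P'$, preserving free points and degrees of residue extensions. By Lemma~\ref{lm:branch} we obtain a bijection between the branches through $P$ and those through $P'$. We also let the two branches of each leg correspond. By Lemma~\ref{lm:finite}(2), this defines a bijection $C\mapsto C'$ between all the branches of $K$ and of $K'$.

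Let $\mathcal{I}$ be the set of pairs $\lambda=(S,m)$ such that $S$ contains the branch of every leg whose weight is not divisible by $m$. By Lemma~\ref{lm:finite}(1), it is directed and cofinal for inclusion and divisibility. Put $Q_\lambda=Q(S,m)$ and $Q'_\lambda=Q'(S',m)$. For $\nu\leqslant\lambda$ in $\mathcal{I}$, let $H_{\lambda\nu}$ and $H'_{\lambda\nu}$ be the kernels of $Q_\lambda\to Q_\nu$ and $Q'_\lambda\to Q'_\nu$.

\begin{definition}
An isomorphism $Q_\lambda\to Q'_\lambda$ is \textbf{admissible} if it maps $H_{\lambda\nu}$ onto $H'_{\lambda\nu}$ for all $\nu\leqslant\lambda$. In the algebraic case we also require it to be an isomorphism over $G_k$, compatible with the map $\delta$ in~\eqref{eq:delta} for a fixed component $E_0$ of the original fibre.
\end{definition}

\begin{proposition}
\label{prop:adm}
For every $\lambda\in\mathcal{I}$ there is an admissible isomorphism $Q_\lambda\to Q'_\lambda$.
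\end{proposition}
\proof
An admissible isomorphism induces one for every smaller index, so we are free to enlarge $\lambda=(S,m)$. Choose a stage $(\Lambda,s)$ such that each element of $S$ is the branch of a leg in $\Lambda$ or passes through an ordinary point of this stage, and add to $S$ the branches of all the legs in $\Lambda$. The legs outside $\Lambda$ have weight divisible by $m$, so the defect of the stage is divisible by $m$.

For each branch in $S$ through an ordinary point, blow up its first $n$ infinitely near points, and do the same for the corresponding branch of $K'$. For large $n$, both divisors $Z$ and $Z'$ have simple normal crossings. By Lemma~\ref{lm:blow} the matching extends to the inverse images of $Y$ and $Y'$, which we denote by the same letters, and it preserves the marked points. By Proposition~\ref{prop:stack}, Lemma~\ref{lm:tail} and Proposition~\ref{prop:level} we obtain an isomorphism
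\begin{align}
\phi:Q_\lambda\simeq\pi_1(\mathcal{Y})\xrightarrow{\sim}\pi_1(\mathcal{Y}')\simeq Q'_\lambda.
\end{align}

It remains to check the kernels. Let $\nu=(S_1,m_1)\leqslant\lambda$. Let $H\subset Q_\lambda$ be the closed normal subgroup generated by the $m_1$-th powers in the images of the maps $\rho_P$ for $P\in Y$. It contains the $m_1$-th powers of the inertia groups of all components of $Z$, including those in the tails, and $\phi(H)=H'$. Modulo $H$, the group $H_{\lambda\nu}$ is generated by the inertia groups of the branches $C\in S-S_1$.

If $C$ passes through an ordinary point, then $\phi$ maps its inertia groups onto those of $C'$, since it is compatible with the maps $\rho_P$. If $C$ is the branch of a leg, put $P=F_s\cap F_{s+1}$. By~\eqref{eq:tail}, inertia groups of $C$ and $C'$ consist respectively of the elements
\begin{align}
\rho_P(\zeta^{-x_{s+1}},\zeta^{x_s})\qquad\textrm{and}\qquad\rho_{P'}(\zeta^{-x'_{s+1}},\zeta^{x'_s}).
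\end{align}
As $\nu\in\mathcal{I}$ and $C\notin S_1$, the weight of the leg is divisible by $m_1$. By~\eqref{eq:cong} the exponents agree modulo $m_1$, so the two groups correspond modulo $H$ and $H'$, up to conjugation. Therefore $\phi(H_{\lambda\nu})=H'_{\lambda\nu}$.
\endproof

\begin{theorem}
\label{th:iso}
Let $X$ and $X'$ be models of surface fields $K$ and $K'$.
\begin{enumerate}
\item If $k=k'$ and $X_0\simeq X'_0$ over $k$, then $G_K\simeq G_{K'}$ over $G_k$.
\item If $k$ and $k'$ are algebraically closed of the same cardinality, and there is an isomorphism $\Gamma(X)\simeq\Gamma(X')$ preserving the genera, then $G_K\simeq G_{K'}$.
\end{enumerate}
\end{theorem}
\proof
By~\ref{num:exist} there is a matching, and we use the construction above. By~\ref{num:delta}, there are only finitely many continuous homomorphisms from $Q_\lambda$ to a given finite group with a given restriction to $D$. Hence the homomorphisms $Q_\lambda\to Q'_\lambda$ compatible with $\delta$ form a profinite set. The same holds in the opposite direction, and composition is continuous.

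The pairs $(\phi,\phi^{-1})$ with $\phi$ admissible are cut out by closed conditions, so they form a profinite set $T_\lambda$. It is non-empty by Proposition~\ref{prop:adm}. The sets $T_\lambda$ form an inverse system with continuous transition maps, whose limit is therefore non-empty. By~\eqref{eq:lim}, an element of the limit is the desired isomorphism.
\endproof

\begin{corollary}
\label{cor:witt}
Let $k$ be a field of characteristic $0$. The fields $k((x,y))$ and $k((x))(y)$ are not isomorphic, but their absolute Galois groups are isomorphic over $G_k$, and their Witt rings are isomorphic.
\end{corollary}
\proof
The first field is generated by the elements which are $n$-th powers for all $n$, since these include $1+(x,y)k[[x,y]]$. In the second field all such elements lie in $k((x))$. The blow-up of the closed point of $\operatorname{Spec}k[[x,y]]$ and the scheme $\mathbb{P}^1_{k[[x]]}$ both have closed fibre $\mathbb{P}^1_k$, so Theorem~\ref{th:iso} applies. An isomorphism over $G_k$ identifies the square class groups, fixes the class of $-1$ and preserves cup products. The Witt rings are then isomorphic by Harrison's criterion (see \cite{PSCL}).
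\endproof

\begin{remark}
For $k=\mathbb{C}$, the quotient of $G_K$ by the inertia groups of all branches is trivial for $K=\mathbb{C}((x,y))$, and is $\widehat{\mathbb{Z}}$ for $K=\mathbb{C}((x))(y)$. So no isomorphism between these two groups matches the inertia groups of the branches.
\end{remark}

\section{Reconstruction of the dual graph}
\label{sec:graph}

\subsection{}
In this section the residue fields are algebraically closed, and we fix an isomorphism $\Phi:G_K\to G_{K'}$ and an odd prime $\ell$. We only use that $R$ and $R'$ are excellent and henselian, not that they are complete.

Denote by $\mathcal{V}$ the set of vertical divisors of $K$; it has the cardinality of $k$. If $w$ is a valuation of $\overline{K}$ above $E\in\mathcal{V}$, its decomposition group $D_w$ is a central extension of $G_{k(E)}$ by the inertia group $I_w\simeq\widehat{\mathbb{Z}}$. As $G_{k(E)}$ is free of infinite rank, $I_w$ is the centre of $D_w$. We use two results from valuation theory:
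\begin{enumerate}
\item (\cite{EK}) Let $M$ be a field of characteristic $0$ such that $G_M$ is a non-procyclic pro-$\ell$ group with a non-trivial closed abelian normal subgroup. Then $M$ has a henselian valuation whose value group is not $\ell$-divisible.
\item (F.~K.~Schmidt, \cite[Thm. 4.4.1]{EP}) A field with two independent non-trivial henselian valuations is separably closed. In particular $D_{w_1}\cap D_{w_2}=1$ for distinct $w_1$ and $w_2$ as above.
\end{enumerate}

\begin{proposition}
\label{prop:local}
The isomorphism $\Phi$ maps the groups $D_w$ bijectively onto the groups $D_{w'}$. In particular it induces a bijection $\mathcal{V}\to\mathcal{V}'$, written $E\mapsto E'$.
\end{proposition}
\proof
Let $H$ be a Sylow $\ell$-subgroup of $D_w$. It is non-abelian, has non-trivial centre and contains $\mathbb{Z}_\ell^2$. The fixed field $M$ of $\Phi(H)$ therefore has a henselian valuation $u$ whose value group is not $\ell$-divisible. As $M/K'$ is algebraic, $u(K'^\times)$ is not $\ell$-divisible either. Let $\mathcal{O}$ be the valuation ring of $K'$ generated by $R'$ and the ring of $u_{|K'}$.

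Suppose that $\mathcal{O}=K'$. Then $u$ is not bounded below on the maximal ideal $\mathfrak{m}'$ of $R'$. If $\dim R'=2$, then for each non-zero $b\in R'$ there is $a\in\mathfrak{m}'$ with $u(a^\ell b)<0$. Hence $u(a^\ell b)=u(1+a^\ell b)$, and $1+a^\ell b$ is an $\ell$-th power. So $u(K'^\times)$ is $\ell$-divisible, a contradiction. If $\dim R'=1$, the algebraic closure of $\operatorname{Frac}R'$ in $M$ is henselian for $u$ and for the $\mathfrak{m}'$-adic valuation, and these are independent. So this subfield is algebraically closed, and $M$ has cohomological dimension at most $1$. This is impossible since $G_M$ contains $\mathbb{Z}_\ell^2$.

Thus $\mathcal{O}\neq K'$, and $\Phi(H)$ lies in a decomposition group of $\mathcal{O}$. If the centre of $\mathcal{O}$ is a closed point on every model, then its residue field is $k'$. If the centre is the generic point of a branch, then $\mathcal{O}$ has the same decomposition groups as its composite with the henselian valuation of the branch, whose residue field is again $k'$. In both cases the decomposition group is abelian. Hence $\mathcal{O}$ is a vertical divisor, and $\Phi(H)\subset D_{w'}$ for some $w'$.

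Any $\sigma\in\Phi(D_w)$ centralizes the non-trivial subgroup $\Phi(H\cap I_w)$ of $D_{w'}$. So $D_{w'}\cap D_{\sigma w'}\neq1$, and $\sigma\in D_{w'}$. This shows $\Phi(D_w)\subset D_{w'}$. By symmetry $\Phi^{-1}(D_{w'})\subset D_{w_1}$ for some $w_1$, and necessarily $w_1=w$, which finishes the proof.
\endproof

\subsection{}
Choose an $\ell$-th root of unity. For every model $X$, the residue maps give an exact sequence of Artin-Mumford type (compare \cite{AM}, \cite{COP})
\begin{align}
\label{eq:AM}
0\to H^2(G_K,\mathbb{Z}/\ell)\xrightarrow{(\partial_F)}\bigoplus_Fk(F)^\times/\ell\xrightarrow{\operatorname{ord}}\bigoplus_P\mathbb{Z}/\ell,
\end{align}
where $F$ runs over the prime divisors and $P$ over the closed points of $X$. Indeed, by proper base change $H^3(X,\mathbb{Z}/\ell)=0$, and $H^2(X,\mathbb{Z}/\ell)$ is generated by the classes of transversal branches. The exactness then follows from purity and the coniveau spectral sequence.

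We define the \textbf{support} of $\alpha\in H^2(G_K,\mathbb{Z}/\ell)$ as
\begin{align}
\operatorname{supp}(\alpha)=\{E\in\mathcal{V}:\partial_E\alpha\neq0\}.
\end{align}
Since $k(E)$ has cohomological dimension $1$, the residue $\partial_E\alpha$ is the restriction of $\alpha$ to
\begin{align}
\label{eq:res}
H^2(D_w,\mathbb{Z}/\ell)\simeq H^1(G_{k(E)},\operatorname{Hom}(I_w,\mathbb{Z}/\ell)).
\end{align}
By Proposition~\ref{prop:local}, supports are preserved by $\Phi$.

\subsection{}
\label{num:active}
Given $\alpha$, choose $X$ such that $X_0$ and the branches $C$ with $\partial_C\alpha\neq0$ form a simple normal-crossing divisor $Z$. At a singular point of $Z$, the two residues of $\alpha$ have opposite orders; we call the point \textbf{active} if these orders are non-zero. At all other points the orders vanish.

Blow up a closed point. By~\eqref{eq:AM}, if the point is not active, the residue on the exceptional line has order $0$ everywhere, so it is trivial. If the point is active, both new singular points are active. Therefore $\operatorname{supp}(\alpha)$ consists of the components $E$ of $X_0$ with $\partial_E\alpha\neq0$ and, for each active point, the infinitely many divisors obtained by repeatedly blowing up singular points of the total transform of $Z$ above it.

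In particular, the classes with support contained in $\{E\}$ form the group $H^1(E,\mathbb{Z}/\ell)$. It follows that $E$ and $E'$ have the same genus.

\subsection{}
Let $W\subset\mathcal{V}$ be finite and let $E,F\in\mathcal{V}-W$. Choose a model $X$ on which all these divisors appear. We write $E\sim_WF$ if $E$ and $F$ lie in the same connected component of the graph $\Gamma(X)-W$. This does not depend on $X$, since a blow-up subdivides an edge or adds a leaf.

\begin{lemma}
\label{lm:path}
We have $E\sim_WF$ if and only if there is a class whose support contains $E$ and $F$, avoids $W$, and is minimal among infinite supports. Consequently $E\sim_WF$ if and only if $E'\sim_{W'}F'$.
\end{lemma}
\proof
Let $E=E_1,\dots,E_r=F$ be a simple path in $\Gamma(X)-W$. Prolong it by two disjoint transversal branches, one on $E_1$ and one on $E_r$, and let $P_0,\dots,P_r$ be the successive intersection points. As $\operatorname{Pic}^0(E_i)$ is divisible, there is a function on $E_i$ with divisor $P_i-P_{i-1}$ modulo $\ell$. By~\eqref{eq:AM} there is a class $\alpha$ with these residues, suitable residues on the two branches, and no others. Its support is infinite, contains $E$ and $F$, and avoids $W$.

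Let $\beta$ have infinite support contained in that of $\alpha$, and pass to a model as in~\ref{num:active} for both classes. The active points of $\beta$ lie on the path, and there is at least one. Since the orders of a function on a projective curve add up to $0$, all the points of the path are active for $\beta$. So the two supports are equal.

Conversely, let $\alpha$ be as in the statement, and choose $X$ as in~\ref{num:active} containing $W$, $E$ and $F$. Group the residues of $\alpha$ according to the components of $\Gamma(X)-W$, each branch going with the vertex that it meets. No point on a vertex in $W$ is active, so by~\eqref{eq:AM} each group comes from a class. The supports of these classes form a partition of $\operatorname{supp}(\alpha)$, and one of them is infinite. By minimality it is the whole support, whence $E\sim_WF$.
\endproof

\begin{proposition}
\label{prop:graph}
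Let $X$ be a model of $K$ with set of components $W$. Let $X'$ be a model of $K'$ on which the divisors in $W'$ appear and are pairwise disjoint. Then, through the bijection $W\to W'$, the graph $\Gamma(X')$ is obtained from $\Gamma(X)$ by subdividing the edges and attaching trees. All the new vertices have genus $0$.
\end{proposition}
\proof
Say that an equivalence class for $\sim_W$ is \emph{adjacent} to $E\in W$ if its members are equivalent to $E$ for $\sim_{W-\{E\}}$. The classes correspond to the closed points of $X_0$, by taking centres, and a class is adjacent to $E$ exactly when its point lies on $E$. So every class is adjacent to one or two vertices, and those adjacent to two are the edges of $\Gamma(X)$.

By Lemma~\ref{lm:path}, the classes for $\sim_{W'}$ have the same adjacencies. They correspond to the components of $\Gamma(X')-W'$ and to the free points on the vertices in $W'$. Contract each component of $\Gamma(X')-W'$ to a point and merge parallel edges. The result is $\Gamma(X)$ with each edge subdivided once and some leaves added. Hence
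\begin{align}
b_1(\Gamma(X))\leqslant b_1(\Gamma(X')),
\end{align}
with equality only if each component of $\Gamma(X')-W'$ is a tree, joined by a single edge to each adjacent vertex. The first Betti number does not depend on the model, so equality holds by symmetry. Finally, the divisors outside $W$ have genus $0$, and so do those outside $W'$ by~\ref{num:active}.
\endproof

\section{The classification}

\begin{theorem}
\label{th:geom}
Let $K$ and $K'$ be surface fields with algebraically closed residue fields. The following are equivalent:
\begin{enumerate}
\item $G_K\simeq G_{K'}$;
\item $k$ and $k'$ have the same cardinality, and there are models $X$ and $X'$ with an isomorphism $\Gamma(X)\simeq\Gamma(X')$ preserving the genera.
\end{enumerate}
\end{theorem}
\proof
By Theorem~\ref{th:iso}, (2) implies (1). Conversely, the cardinalities agree by Proposition~\ref{prop:local}. Blowing up a node subdivides an edge, and blowing up a free point adds a leaf. So the graph $\Gamma(X')$ in Proposition~\ref{prop:graph}, with its genera, is the dual graph of a blow-up of $X$.
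\endproof

\subsection{}
For sub-$p$-adic residue fields we use the following case of \cite[Thm. B]{Moc}: if $L$ and $L'$ are function fields of geometrically connected curves over a sub-$p$-adic field $\kappa$, then every isomorphism $G_L\simeq G_{L'}$ over $G_\kappa$ is induced, up to an inner automorphism from the geometric subgroup, by a unique $\kappa$-isomorphism of fields.

\begin{theorem}
\label{th:arith}
Let $K$ and $K'$ be surface fields with the same sub-$p$-adic residue field $k$. The following are equivalent:
\begin{enumerate}
\item $G_K\simeq G_{K'}$ over $G_k$;
\item there are models $X$ and $X'$ with $X_0\simeq X'_0$ over $k$.
\end{enumerate}
\end{theorem}
\proof
By Theorem~\ref{th:iso}, (2) implies (1). Conversely, let $\Phi$ be an isomorphism over $G_k$. We apply Section~\ref{sec:graph} to its restriction to the kernels of the maps to $G_k$, that is, after replacing $R$ and $R'$ by their strict henselizations. The bijection $\mathcal{V}\to\mathcal{V}'$ between the geometric vertical divisors is $G_k$-equivariant. Choose models $X$ and $X'$ of $K$ and $K'$ whose base changes are as in Proposition~\ref{prop:graph}.

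The decomposition group of $w$ in $G_K$ is the normalizer of the geometric group $D_w$, and $I_w$ is the centre of $D_w$. Both are preserved by $\Phi$. Applying Mochizuki's theorem to their quotients, we obtain a $G_k$-equivariant family of isomorphisms of curves over $\overline{k}$
\begin{align}
\psi_E:E\xrightarrow{\sim}E',\qquad E\in W.
\end{align}

By the proof of Proposition~\ref{prop:graph}, the classes for $\sim_W$ which are adjacent to $E$ correspond bijectively to the points of $E$, and also to the points of $E'$. We claim that the resulting bijection $P\mapsto P'$ is $\psi_E$. For distinct $P_1,P_2\in E$, blow up these two points and apply the construction of Lemma~\ref{lm:path} to the path formed by $E$ and the two exceptional curves. This gives a class $\alpha$ whose residue on $E$ is ramified exactly at $P_1$ and $P_2$, and whose support lies in the union of $\{E\}$ and the classes of $P_1$ and $P_2$. By~\ref{num:active}, the residue of $\Phi(\alpha)$ on $E'$ is unramified outside $P'_1$ and $P'_2$. By~\eqref{eq:res}, the two residues correspond under $\psi_E$ up to a non-zero scalar. Thus $\psi_E(\{P_1,P_2\})=\{P'_1,P'_2\}$, and the claim follows by varying $P_2$.

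It follows that over $\overline{k}$, the curve $X'_0$ is obtained from $X_0$, in a $G_k$-equivariant way, by replacing each node by a chain of projective lines and attaching trees of projective lines at regular points. The stabilizer of a geometric node of $X_0$ fixes the two components through it, since the components of $X_0$ over $k$ are regular. It therefore fixes each member and each node of the corresponding chain. So the chain above a node $P$ consists of projective lines over $k(P)$ joined at $k(P)$-points, and we can produce it by blowing up nodes of $X_0$. Similarly, starting from the root, each component of a tree is a projective line over the residue field of its point of attachment, and we produce it by blowing up that point. The resulting model of $K$ has reduced closed fibre isomorphic to $X'_0$, which finishes the proof.
\endproof

\end{document}
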